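\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\K{\mathbb K}
\newcommand\PP{\mathbb P}
\newcommand\OO{\mathcal O}
\newcommand\MM{\mathcal M}
\newcommand\RR{\mathcal R}
\newcommand\NN{\mathcal N}
\newcommand\GG{\mathcal G}
\newcommand\II{\mathcal I}
\newcommand\JJ{\mathcal J}
\newcommand\VV{\mathcal V}
\newcommand\LL{\mathcal L}
\newcommand\sF{\mathsf F}
\newcommand\sB{\mathsf B}
\newcommand\sP{\mathsf P}
\newcommand\lc{\mathfrak l_c}
\newcommand\Lo{\otimes^{\mathbf L}}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\Var{Var}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\PGL{PGL}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\End{End}
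\DeclareMathOperator\Tor{Tor}
\DeclareMathOperator\Conf{Conf}
\DeclareMathOperator\PConf{PConf}

\begin{document}

\title[Variance over a fixed finite field]{Variance of sums in arithmetic progressions for higher degree $L$-functions over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hall, Keating and Roditty-Gershon found the variance in arithmetic progressions of the von Mangoldt function of a degree $r$ $L$-function over $\F_q(t)$, in the limit $q\to\infty$. We prove the corresponding asymptotic when $q$ is fixed and the modulus grows. It holds for every tame, pure, geometrically irreducible Galois representation of degree $r\ge2$, for almost all square-free moduli $c$, and for sums over degree $n\le\kappa\deg c$, provided that $q$ is large in terms of $r$ and $\kappa$. In particular it exhibits the predicted transition at $n=r\deg c$. We also show that the zeros of the Dirichlet twists have random unitary correlations, for Fourier support of any prescribed size. The main ingredient is a vanishing theorem for the homology of pure surface braid groups.
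\end{abstract}

\maketitle

\section{Introduction}

\subsection{Analytic motivation}

Let $F$ be a primitive $L$-function of degree $r$ over $\mathbb Q$, and let $\Lambda_F(n)$ be the coefficients of $-F'/F$. Sum $\Lambda_F(n)$ over the integers $n\le X$ in a reduced class modulo $Q$, and let the class vary. Random matrix heuristics predict a variance of
\[
 \frac X{\phi(Q)}\min\{\log X,\ r\log Q\}.
\]
For the zeta function and $Q<X$ this is Hooley's conjecture, and the minimum is always the second entry. For $r\ge2$ both entries occur. Bui, Keating and Smith \cite{BKS} discovered this change of behaviour in the parallel problem for short intervals, and related it, under the Riemann hypothesis, to the pair correlation of zeros. The transition at $X=Q^r$ is out of reach. Orthogonality of characters handles $X<Q$, and the asymptotic large sieve \cite{CIS}, which averages over the modulus, stops short of $X=Q^2$.

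\subsection{Function-field analogue}

Let $\MM_n$ be the set of monic polynomials of degree $n$ in $\F_q[t]$, and let $s$ be monic and square free. Let $\rho$ be an $r$-dimensional $\ell$-adic Galois representation of $\F_q(t)$, unramified away from $s$ and $\infty$. Call $\rho$ \emph{admissible of weight $w$} if it is tamely ramified, geometrically irreducible and pure of weight $w$. For a prime $P$ let $a_{P,i}$ be the trace of $\mathrm{Frob}_P^i$ on the inertia invariants. Put $\Lambda_\rho(P^i)=a_{P,i}\deg P$, let $\Lambda_\rho$ vanish away from prime powers, and set
\[
 S_{n,c}(A)=\sum_{f\in\MM_n,\ f\equiv A\bmod c}\Lambda_\rho(f).
\]
We write $\Var_A$ for the variance over the $\phi(c)$ reduced classes $A$.

Extending work of Keating and Rudnick \cite{KR} in degree one, Hall, Keating and Roditty-Gershon \cite{HKR} proved
\begin{equation}\label{eq:HKR}
 \lim_{q\to\infty}\frac{\phi(c)}{q^{n(1+w)}}\Var_A[S_{n,c}(A)]=\min\{n,R\},\qquad R=r\deg c+O_\rho(1),
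\end{equation}
for square-free $c$, under hypotheses on $\gcd(c,s)$ and on the local monodromy of $\rho$. Forey, Fres\'an and Kowalski \cite{FFK} obtained such a limit under other hypotheses, and Sawin \cite{Sa1} and Hochfilzer \cite{Ho} treated short intervals. In all these results the degrees stay fixed while $q$ grows. The closer analogue of the problem over $\mathbb Q$ keeps $q$ fixed and lets the modulus grow. That is the subject of our main theorem.

Let $\omega(c)$ be the number of prime factors of $c$, and put
\[
 \lc=\log(2+\omega(c)),\qquad \delta=\frac1{200r^2}.
\]

\begin{theorem}\label{thm:main}
Let $r\ge2$ and $\kappa\ge1$. There are constants $q_0=q_0(r,\kappa)$ and $B=B(r)$ with the following property. Let $q\ge q_0$ be a prime power, let $\rho$ be admissible of degree $r$ and weight $w$, and let $m$ be sufficiently large. Then all but at most $q^{(1-\delta)m}$ of the square-free $c\in\MM_m$ satisfy
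\[
 \frac{\phi(c)}{q^{n(1+w)}}\Var_A[S_{n,c}(A)]=\min\{n,rm\}+O(\lc^B)
 \qquad\text{for all }1\le n\le\kappa m.
\]
The implied constant and the lower bound on $m$ depend only on $r$, $\kappa$ and $\deg s$.
\end{theorem}

The error is $O((\log m)^B)$. The exceptional set is small enough for the theorem to apply to almost all prime moduli, and for those the error is $O(1)$. For $\kappa>r$ both sides of the transition are covered. For example, the Legendre curve $y^2=x(x-1)(x-t)$, over a fixed field of large odd order, has normalized variance $\min\{n,2\deg c\}+O(1)$ for almost all primes $c$ and all $n\le\kappa\deg c$.

Nothing is assumed about $\gcd(c,s)$ or the characteristic. Three restrictions remain, and we do not know how to remove them: $\rho$ is tame, some moduli are excluded, and $q_0$ depends on $\kappa$.

\subsection{Underlying equidistribution theorem}

The zeros of the twist of $\rho$ by a character $\varphi$ define a conjugacy class $\theta_\varphi$ in a unitary group $U_R$. Behind \eqref{eq:HKR} is the fact that the average of $\Tr V(\theta_\varphi)$ tends to zero as $q\to\infty$, for each non-trivial irreducible representation $V$. For fixed $q$ we need a saving which is exponential in $\deg c$, for representations which grow with $\deg c$. Theorem~\ref{thm:equi} supplies it. It also gives the $k$-level correlations of the zeros (Theorem~\ref{thm:corr}).

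Sawin \cite{Sa2} proposed that large representations should cancel in this way, because of the vanishing of cohomology. For quadratic characters, Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} reduced the moment conjecture to a uniform homological stability statement. This was proved by Miller, Patzt, Petersen and Randal-Williams \cite{MPPR}, and applied to ratios by Wang \cite{Wa}. The use of homological stability at fixed $q$ goes back to \cite{EVW}. Our Lemma~\ref{lem:compare} is modelled on the comparison argument of \cite{MPPR}.

There are two further difficulties here. First, the characters modulo $c$ do not form an algebraic family. We sort them by their local monodromy and let $c$ move. A theorem of Budur and Wang on jump loci then reduces us to characters whose local monodromies are nearly all equal. Second, the answer depends on the irreducibility of $\rho$, which is invisible in any disc where $\rho$ is unramified. We deform the local monodromies to $1$. In that limit irreducibility imposes linear equations on a Grassmannian, and the Koszul property of Grassmannians does the work done in \cite{MPPR} by Borel's theorem and by connectivity results for arithmetic groups.

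\subsection{Overview}

Notation and two lemmas on characters of $U_R$ are in \S\ref{sec:frame}. In \S\ref{sec:twist} we expand these characters as sums over polynomials and treat small representations. The equidistribution theorem is proved in \S\ref{sec:equi}, and \S\ref{sec:sums} deduces the variance and the correlations. The topological theorem used in \S\ref{sec:equi} is proved in \S\ref{sec:top}. Examples are given in \S\ref{sec:ab}. Two appendices contain a lemma on differential graded modules and a bound for Betti numbers.

\section{Framework}\label{sec:frame}

\subsection{Notation}

We identify $\bar{\mathbb Q}_\ell$ with $\C$, and purity refers to this identification. After a constant twist we may assume $w=0$. Besides $r$ and $\kappa$ we fix an integer $k\ge2$. The letter $C$ denotes constants depending only on $r,k,\kappa$, and $q$ is large in terms of these. The exponent $B$ depends only on $r,k$. Implied constants, and the lower bound on $m$, may also depend on $\deg s$.

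We write $\PConf_N(X)$ and $\Conf_N(X)$ for the spaces of $N$ distinct ordered and unordered points of $X$. The transpose of a partition $\alpha$ is $\alpha'$, and $\mathbb S_\alpha$ is its Schur functor.

\subsection{Representations of the unitary group}

Let $\alpha,\beta$ be partitions with $|\alpha|=|\beta|$ and $\alpha_1'+\beta_1'\le R$. Let $V=V_{\alpha,\beta}$ be the representation of $\GL_R$ with highest weight $(\alpha_1,\alpha_2,\dots,0,\dots,-\beta_2,-\beta_1)$, and call $|V|=|\alpha|$ its \emph{size}. These are the irreducible representations of $\PGL_R$. Let $\VV_k$ consist of the non-trivial ones for which $\alpha$ and $\beta$ each have at most $k$ diagonal boxes. It has $O(j^{4k})$ members of size $j$.

\begin{lemma}\label{lem:traces}
Let $\mathbf n\in\mathbb Z^k$ have sum zero. Then
\[
 \prod_i\Tr\theta^{n_i}=\int_{U_R}\prod_i\Tr\theta^{n_i}\,d\theta+\sum_{V\in\VV_k,\ 2|V|\le\sum|n_i|}e(\mathbf n,V)\Tr V(\theta).
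\]
For each $V$, the sum of $|e(\mathbf n,V)|$ over $\max|n_i|\le Y$ is $O_k((R+Y)^{k-2})$.
\end{lemma}

\begin{proof}
The product is a combination of constituents of $\End(\C^R)^{\otimes j}$ with $2j=\sum|n_i|$, which bounds the size. Let $\lambda$ be the highest weight of $V$ and $\varrho=(R-1,\dots,0)$. By Weyl's formula, $e(\mathbf n,V)$ is a signed count of the ways of adding each $n_i$ to some entry of $\varrho$ so as to obtain a permutation of $\varrho+\lambda$. So at most $k$ entries of $\varrho+\lambda$ lie outside $[0,R-1]$. The numbers of entries above and below this interval are the numbers of diagonal boxes of $\alpha$ and $\beta$.

If $\lambda\ne0$, at least two entries of $\varrho$ are absent from $\varrho+\lambda$, since the two vectors have the same sum. These entries must be among those used. If $u$ entries are used, they can be chosen in $O(R^{u-2})$ ways, their final values in $O(1)$ ways, and then $\mathbf n$ in $O((1+Y)^{k-u})$ ways.
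\end{proof}

For $x=(x_1,\dots,x_{2k})$ put $p_n(x)=\sum_{i\le k}(x_i^n-x_{k+i}^n)$, and define
\begin{equation}\label{eq:Z}
 Z(\theta;x,y)=\exp\sum_{n\ge1}\frac{p_n(x)\Tr\theta^n+p_n(y)\Tr\theta^{-n}-p_n(x)p_n(y)}n.
\end{equation}

\begin{lemma}\label{lem:koike}
If $V\in\VV_k$ has size $j$, then $\Tr V(\theta)$ is a signed sum of at most $(k!\,j^k)^2$ coefficients of $Z$ of bidegree $(j,j)$.
\end{lemma}

\begin{proof}
Read the $p_n$ in \eqref{eq:Z} as the power sums in the ring of symmetric functions. Koike's formula \cite{Ko} says that $\Tr V_{\alpha,\beta}(\theta)$ is then the Hall pairing of $Z$ with $s_\alpha\otimes s_\beta$. By Giambelli's formula and the identity $s_{(a|b)}=\sum_i(-1)^ih_{a+1+i}e_{b-i}$, each of $s_\alpha,s_\beta$ is a signed sum of at most $k!\,j^k$ products $h_{a_1}\cdots h_{a_k}e_{a_{k+1}}\cdots e_{a_{2k}}$. Up to sign, pairing with such a product extracts the coefficient of $\prod x_i^{a_i}$ in our specialization.
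\end{proof}

\section{Twisted $L$-functions}\label{sec:twist}

In this section and the next, $c\in\MM_m$ is square free and prime to $s$.

\subsection{Families of characters}

For a character $\nu$ of $\F_q^\times$, let $\Phi(c,\nu)$ be the set of primitive characters modulo $c$ which restrict to $\nu$. If $fg$ is prime to $c$, then
\begin{equation}\label{eq:orth}
 \sum_{\varphi\in\Phi(c,\nu)}\varphi(f)\bar\varphi(g)=\frac1{q-1}\sum_{a\in\F_q^\times}\bar\nu(a)\sum_{c_1\mid\gcd(c,af-g)}\mu(c/c_1)\phi(c_1).
\end{equation}
Taking $f=g=1$ gives $|\Phi(c,\nu)|\ge4^{-m}q^{m-1}$. By Deligne's theorem \cite{De} and Poincar\'e duality, the complete $L$-functions satisfy
\[
 L(T,\rho\otimes\varphi)=\det(1-\sqrt q\,T\theta_\varphi),\qquad L(T,\rho^\vee\otimes\bar\varphi)=\det(1-\sqrt q\,T\theta_\varphi^{-1})
\]
for a class $\theta_\varphi$ in $U_R$, where $R=rm+O(1)$ depends only on $\rho,m,\nu$. Since $\varphi(t-x)=\nu(-x)\varphi(1-t/x)$, the Euler factor at $\infty$ depends only on $\rho$ and $\nu$. All local Frobenius eigenvalues have absolute value at most one. Define the Weyl sum
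\[
 W(c,\nu,V)=\frac1{|\Phi(c,\nu)|}\sum_{\varphi\in\Phi(c,\nu)}\Tr V(\theta_\varphi).
\]

The series $Z(\theta_\varphi;x,y)$ is a ratio of $4k$ $L$-functions times factors $(1-x_iy_{i'})^{\pm1}$. So for $V\in\VV_k$ of size $j$, Lemma~\ref{lem:koike} writes $\Tr V(\theta_\varphi)$ as a sum of at most $C^j$ terms
\begin{equation}\label{eq:terms}
 \pm\gamma\sum_{f_i\in\MM_{n_i}}a_1(f_1)\cdots a_{4k}(f_{4k})\,\varphi(f)\bar\varphi(g),\qquad f=\prod_{i\le2k}f_i,\quad g=\prod_{i>2k}f_i.
\end{equation}
Here $\deg f,\deg g\le j$. Each $a_i$ is the coefficient function of $L(T,\rho)^{\pm1}$ or $L(T,\rho^\vee)^{\pm1}$, without the factor at $\infty$. The number $\gamma$ is a monomial in $q^{-1/2}$ and the eigenvalues at $\infty$, and $|\gamma|\le q^{-\sum n_i/2}$.

\subsection{Small representations}

\begin{prop}\label{prop:small}
For every $c$ and $\nu$, $\displaystyle\sum_{V\in\VV_k,\ |V|\le m/8}|W(c,\nu,V)|\ll\lc^B$.
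\end{prop}

\begin{proof}
If $f\ne g$, then $af-g$ is non-zero of degree at most $j$, so \eqref{eq:orth} is at most $2^mq^j$ in absolute value. Such terms contribute at most $C^mq^{2j+1-m}\le q^{-m/2}$ to $W$, which is negligible.

The terms with $f=g$ give the same signed sum of coefficients, but of the series $\mathbb EZ$. Here the expectation replaces the $\varphi(P)$, for $P\nmid c$, by independent uniform points of the unit circle. Let $|x_i|,|y_i|\le X\le2$. A prime $P\nmid cs$ of degree $d$ contributes to $\mathbb EZ$ the factor
\[
 1+q^{-d}|a_{P,1}|^2p_d(x)p_d(y)+O\big((X^2/q)^{2d}\big).
\]
The places dividing $s\infty$ contribute $O(1)$. As $\rho$ is geometrically irreducible, Deligne's theorem gives $\sum_{\deg P=d}|a_{P,1}|^2=q^d/d+O(q^{d/2})$. The main term cancels the last term in \eqref{eq:Z}, apart from the missing primes $P\mid c$. So $\mathbb EZ$ is holomorphic on the polydisc, and
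\[
 |\mathbb EZ|\ll\exp\Big(4k^2r^2\sum_{P\mid c}(X^2/q)^{\deg P}\Big).
\]
Take $X=1+1/\lc$. Primes of degree at most $\lc$ contribute at most $e^2(1+\log\lc)$ to the sum, and the others at most $\omega(c)(4/q)^{\lc}\le1$. By Cauchy's inequality the total is $\ll\lc^{30k^2r^2}\sum_jj^{6k}X^{-2j}\ll\lc^B$.
\end{proof}

\subsection{Extension of the constant field}

Fix $\nu$, $m$ and $V\in\VV_k$ with $|V|\le\kappa m$. For $Q=q^e$ let $\nu_e$ be the composite of $\nu$ with the norm from $\F_Q$, and put
\[
 M_e=\sum_c\Big|\sum_{\varphi\in\Phi(c,\nu_e)}\Tr V(\theta_\varphi)\Big|^2.
\]
Here $c$ runs over the monic square-free polynomials of degree $m$ over $\F_Q$ which are prime to $s$.

\begin{prop}\label{prop:descent}
If $M_e=O(Q^u)$ as $e\to\infty$, with any implied constant, then $M_1\le C^mq^u$.
\end{prop}

\begin{proof}
Expand the square by applying \eqref{eq:terms} to $V$ and its dual, and then use \eqref{eq:orth}. Over $\F_Q$ each $\gamma$ becomes $\gamma^e$. Detect the conditions on $c$ by the square of the M\"obius function of $\F_Q[t,1/s]$. Use M\"obius inversion for $\phi(c_1)$ and for coprimality with $c$. Introduce a variable for each partial product and each quotient.

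Then $(Q-1)^2M_e$ is a signed sum of at most $C^m$ terms $\gamma^e\sum\prod_ia_i(f_i)$. In each term there are $O_k(1)$ polynomials $f_i$, of degree at most $Cm$, subject to equations $P_1=\dots=P_v=0$ of degree at most two in their coefficients, with $v\le Cm$. Each weight $a_i$ is of the kind allowed in Proposition~\ref{prop:betti}; the weight $\bar\nu(a)$ comes from a Kummer sheaf. The number of $\lambda\in\F_Q^v$ with $\sum\lambda_iP_i\ne0$ is zero at a solution and $Q^{v-1}(Q-1)$ elsewhere. Hence Proposition~\ref{prop:betti} gives
\[
 (Q-1)^3M_e=\sum_{i\le C^m}\pm\gamma_i^e
\]
with signs and numbers $\gamma_i$ independent of $e$. Cancel equal terms of opposite sign. The hypothesis forces $|\gamma_i|\le q^{u+3}$ for those which remain. Now take $e=1$.
\end{proof}

\section{Equidistribution}\label{sec:equi}

\begin{theorem}\label{thm:equi}
Let $\rho$ be admissible, let $q$ be large in terms of $r,k,\kappa$, and let $m$ be large. With at most $q^{(1-2\delta)m}$ exceptions, the square-free $c\in\MM_m$ prime to $s$ satisfy
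\[
 |W(c,\nu,V)|\le q^{-\delta m}
\]
for every $\nu$ and every $V\in\VV_k$ with $m/8<|V|\le\kappa m$. For these $c$ and every $\nu$,
\begin{equation}\label{eq:l1}
 \sum_{V\in\VV_k,\ |V|\le\kappa m}|W(c,\nu,V)|\ll\lc^B.
\end{equation}
\end{theorem}

The proof is in \S\ref{sec:proofequi}. Fix $\nu$ and $V$ with $|V|>m/8$, and put $D=\lfloor m/(20r^2)\rfloor$.

\subsection{Local systems on configuration space}

Let $X=\mathbb A^1[1/s]$. Choosing a generator of the geometric tame fundamental group of $\mathbb G_m$ identifies $\nu$, and every Kummer sheaf of finite order, with a root of unity. Let $\chi=(\chi_1,\dots,\chi_m)$ be non-trivial roots of unity of order prime to $q$, with product $\nu$. For $z\in\PConf_m(X)$ consider
\begin{equation}\label{eq:sheaf}
 \rho\otimes\bigotimes_i\LL_{\chi_i}(z_i-x).
\end{equation}
Extend it to $\PP^1$ by zero at the $z_i$ and by middle extension elsewhere. Its cohomology lies in degree one and forms a lisse sheaf $E_\chi$ of rank $R$ on $\PConf_m(X)$.

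Lift the zeros of $s$ to the Witt ring of $\bar\F_q$, and embed that ring in $\C$. Being tame, $\rho$ lifts, with the same geometric monodromy. The singular points of \eqref{eq:sheaf} are disjoint sections, so $E_\chi$ lifts too. The configuration space has a compactification with relative normal crossings, and lisse sheaves on it are tame along the boundary by Abhyankar's lemma. So the cohomology of any tensor construction on the $E_\chi$ is the same over $\bar\F_q$ and over $\C$. See \cite[XIII]{SGA1} for these facts.

Over $\C$ the same recipe defines $E_\chi$ for all $\chi\in(\C^\times)^m$ with product $\nu$. These local systems all have rank $R$ and vary algebraically with $\chi$.

\subsection{Jump loci}

Let $\mathcal T$ be the variety of pairs $(\chi,\chi')$ of such tuples. It has dimension $2m-2$. Let $\mathcal Z\subset\mathcal T$ be the locus where
\begin{equation}\label{eq:jump}
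 H_d\big(\PConf_m(X),V(E_\chi)\otimes V^*(E_{\chi'})\big)\ne0\quad\text{for some }d\le D.
\end{equation}

\begin{prop}\label{prop:jump}
The locus $\mathcal Z$ is a finite union of translated subtori of codimension greater than $D$.
\end{prop}

\begin{proof}
Budur and Wang \cite[Th.~11.1.1]{BW} prove the following. If $\mathcal K$ is a bounded constructible complex of $\C$-vector spaces on a smooth complex variety $Y$, then the rank one local systems $L$ with $H^i(Y,\mathcal K\otimes L)\ne0$ form a finite union of translated subtori. By duality the same holds for $H^i_c$.

Write $V(E)=\mathbb S_\lambda(E)\otimes(\det E)^{-u}$ and fix a base point $\chi^0$. The variety of pairs consisting of $z$ and an effective divisor of degree $|\lambda|$ on $\PP^1\smallsetminus z$ is smooth. By the K\"unneth formula, $\mathbb S_\lambda(E_\chi)$ is, up to shift, the direct image with compact supports of a fixed complex on this variety twisted by a rank one system. That system depends homomorphically on $\chi/\chi^0$. So does $\det E_\chi\otimes(\det E_{\chi^0})^{-1}$, because a unit on a torus is a constant times a character. The same applies to $V^*$. Thus $\mathcal Z$ is the preimage of a union of Budur--Wang loci under a translated homomorphism, and so is a finite union of translated subtori.

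Suppose one of them has codimension at most $D$. Then there is a set $I$ of $m-D-2$ indices such that it surjects onto the coordinates $(\chi_i,\chi_i')_{i\in I}$. Choose $i_0\in I$, and require $(\chi_i,\chi_i')$ to take a common value $(\zeta_1,\zeta_2)$ on the other $N=m-D-3$ indices of $I$. Put $\eta_1=(\chi_{i_0}\zeta_1^N)^{-1}$ and $\eta_2=(\chi'_{i_0}\zeta_2^N)^{-1}$. We obtain a translated subtorus $\mathcal Z'\subset\mathcal Z$ which is mapped onto $(\C^\times)^4$ by $(\zeta_1,\zeta_2,\eta_1,\eta_2)$. Let $\OO$ be its local ring at a point where $\zeta_1=\zeta_2=1$ and $\eta_1,\eta_2$ are multiplicatively independent.

Consider a fibre of the fibration of $\PConf_m(X)$ which forgets those $N$ points. Change coordinates on $\PP^1$ so that $z_{i_0}=\infty$ and the other $\deg s+D+3$ punctures lie in the unit disc. We are then in the setting of Theorem~\ref{thm:top}, up to rank one twists of $E_\chi,E_{\chi'}$ which $V$ does not see. For large $m$ we have $N\ge r^2(\deg s+9D+11)$ and $|V|>2D$. So the homology of the fibre vanishes in degrees at most $D$ at a general point of $\mathcal Z'$. By the Serre spectral sequence this contradicts \eqref{eq:jump}.
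\end{proof}

\subsection{Proof of Theorem~\ref{thm:equi}}\label{sec:proofequi}

We first estimate $M_e$ as $e\to\infty$, allowing constants to depend on everything except $e$. The sum over $c$ is the average over $\tau\in\mathfrak S_m$ of the sum over $z\in\PConf_m(X)(\bar\F_q)$ with $z_i^Q=z_{\tau(i)}$. Evaluation at the $z_i$ identifies $(\F_Q[t]/c)^\times$ with the rational points of the $\tau$-twisted form of $\mathbb G_m^m$, independently of $z$. Through Lang torsors, its characters correspond to the tuples with
\begin{equation}\label{eq:types}
 \chi_i=\chi_{\tau(i)}^Q.
\end{equation}
The set $\Phi(c,\nu_e)$ corresponds to the conditions $\chi_i\ne1$ and $\prod\chi_i=\nu$.

A translate of a subtorus $T_1$ contains $O(Q^{\dim T_1})$ pairs satisfying \eqref{eq:types}. Indeed, quotients of such pairs lie in $T_1$ and satisfy \eqref{eq:types}, so they lie in $T_2=\bigcap_a\tau^aT_1$. On the identity component of $T_2$ the equations \eqref{eq:types} define the kernel of an isogeny of degree at most $(Q+1)^{\dim T_2}$.

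Fix $\tau,\chi,\chi'$. The sum over $z$ is the trace of Frobenius on the compactly supported cohomology of a twisted form of $\PConf_m(X)$, with coefficients $V(E_\chi)\otimes V^*(E_{\chi'})$. This sheaf is pure of weight zero. Its Betti numbers are $O(1)$, by comparison with a finite cell complex, and $H_c^{2m-d}\cong H_d$. Outside $\mathcal Z$ the sum is therefore $O(Q^{m-D/2})$. The pairs in $\mathcal Z$ number $O(Q^{2m-2-D})$, and each contributes $O(Q^m)$. Hence $M_e=O(Q^{3m-2-D/2})$.

Proposition~\ref{prop:descent} now gives $\sum_c|W(c,\nu,V)|^2\le C^mq^{m-D/2}$ over $\F_q$ itself. Since $D/2\ge5\delta m-1$, the sum of this over all $\nu$ and $V$ is at most $q^{(1-4\delta)m}$. Markov's inequality gives the first assertion, and Proposition~\ref{prop:small} then gives \eqref{eq:l1}.\qed

\section{Sums in Arithmetic Progressions}\label{sec:sums}

\subsection{Correlations of zeros}

Let $h$ be a bounded function on the hyperplane $\sum\xi_i=0$ in $\mathbb R^k$, supported where $\sum|\xi_i|\le\kappa$. Put
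\[
 \mathrm{Cor}_h(\theta)=R^{-k}\sum_{n_1+\dots+n_k=0}h(\mathbf n/R)\prod_i\Tr\theta^{n_i}.
\]
For smooth $h$, Poisson summation identifies this with the $k$-level correlation sum of the rescaled eigenangles, repeated indices included, for the test function with Fourier transform $h$. Its Haar average tends to the GUE value as $R\to\infty$.

\begin{theorem}\label{thm:corr}
Let $\rho$ be admissible, let $q$ be large in terms of $r,k,\kappa$, and let $m$ be large. With at most $q^{(1-2\delta)m}$ exceptions, the square-free $c\in\MM_m$ prime to $s$ satisfy, for every $\nu$,
\[
 \frac1{|\Phi(c,\nu)|}\sum_{\varphi\in\Phi(c,\nu)}\mathrm{Cor}_h(\theta_\varphi)=\int_{U_R}\mathrm{Cor}_h(\theta)\,d\theta+O\Big(\frac{\|h\|_\infty\lc^B}{m^2}\Big).
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:traces}, the non-constant part of $\mathrm{Cor}_h$ involves only $V\in\VV_k$ of size at most $\kappa rm$, with coefficients $O(\|h\|_\infty R^{-2})$. Apply \eqref{eq:l1} with $\kappa r$ in place of $\kappa$.
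\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Take $k=2$. Apply Theorem~\ref{thm:equi}, with $2\kappa$ in place of $\kappa$, to each twist of $\rho$ by a character modulo $s$. These twists are admissible. Discard every $c\in\MM_m$ with a divisor of degree at least $3m/4$ which is exceptional for one of them. This removes at most $q^{\deg s}\,m\,q^{m-3\delta m/2}\le q^{(1-\delta)m}$ moduli.

Let $c$ be one of the remaining square-free moduli, and let $\mathbb E$ denote the average over all characters $\varphi$ modulo $c$. Orthogonality gives
\[
 \phi(c)\Var_A[S_{n,c}(A)]=\mathbb E\big[1_{\varphi\ne1}|b_n(\varphi)|^2\big],\qquad b_n(\varphi)=\sum_{f\in\MM_n}\Lambda_\rho(f)\varphi(f).
\]
Write $\varphi=\varphi_0\varphi_1$, where $\varphi_0$ is a character modulo $\gcd(c,s)$ and $\varphi_1$ has conductor $c_1$ prime to $s$. Put $u=m-\deg c_1$. The primes $P\mid c$ with $P\nmid s$ are omitted from $c_1$ independently, with probabilities $1/(q^{\deg P}-1)$. Splitting them at degree $\lc$ gives $\mathbb Eu^2\ll\lc^2$.

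Let $\theta_\varphi$ be the class attached to the complete $L$-function, which is a polynomial since $r\ge2$. Comparing Euler factors gives
\begin{equation}\label{eq:explicit}
 b_n(\varphi)=-q^{n/2}\Tr\theta_\varphi^n+O(1+u).
\end{equation}
Group the characters by $\varphi_0$, by $c_1$ and by the restriction of $\varphi_1$ to $\F_q^\times$. Recall that $\int_{U_R}|\Tr\theta^n|^2d\theta=\min\{n,R\}$; see \cite{DE}. On a group with $u\le m/4$, Lemma~\ref{lem:traces} and \eqref{eq:l1} show that the average of $|\Tr\theta_\varphi^n|^2$ is
\[
 \min\{n,R\}+O(\lc^B)=\min\{n,rm\}+O(u+\lc^B).
\]
When $u>m/4$, which includes $\varphi=1$, both $|\Tr\theta_\varphi^n|^2$ and $\min\{n,rm\}$ are $O(u^2)$. Therefore, taking $B\ge2$,
\[
 \mathbb E\big[1_{\varphi\ne1}|\Tr\theta_\varphi^n|^2\big]=\min\{n,rm\}+O(\lc^B).
\]
By \eqref{eq:explicit} and Cauchy--Schwarz, replacing $\Tr\theta_\varphi^n$ by $q^{-n/2}b_n(\varphi)$ changes the left side by $O(\lc^2+q^{-n/2}\lc(n+\lc^B)^{1/2})=O(\lc^B)$.\qed

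\section{Exhibiting Homological Vanishing}\label{sec:top}

This section is purely topological. Let $\OO$ be the local ring of an irreducible complex variety at a closed point, and $\K$ its fraction field. Let $S$ be a finite subset of the open unit disc and $\Sigma=\C\smallsetminus S$. For $\epsilon=1,2$ we are given $\zeta_\epsilon,\eta_\epsilon\in\OO^\times$ and a sheaf $\GG_\epsilon$ of $\OO$-modules on $\C$. We assume the following.
\begin{enumerate}
\item The elements $\zeta_1,\zeta_2$ are multiplicatively independent and have residue $1$. The residues of $\eta_1,\eta_2$ are multiplicatively independent.
\item On $\Sigma$, the sheaf $\GG_\epsilon$ is a local system of free modules of rank $r$ with irreducible reduction. Its monodromy along the unit circle is the scalar $\eta_\epsilon$.
\item Near each point of $S$, it is either an extension by zero or the scalar extension of a complex middle extension.
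\end{enumerate}
For $z\in\Conf_N(\Sigma)$ let $\LL_z^\epsilon$ be the rank one system on $\C\smallsetminus z$ with monodromy $\zeta_\epsilon$ about each point of $z$. The free modules
\[
 E_N^\epsilon=H^1_c(\C\smallsetminus z,\GG_\epsilon\otimes\LL^\epsilon_z)
\]
form a local system on $\Conf_N(\Sigma)$, well defined up to a rank one twist. Its rank is $rN+R_\epsilon$, with $0\le R_\epsilon\le r|S|$.

\begin{theorem}\label{thm:top}
Let $V_\epsilon=V_{\alpha^\epsilon,\beta^\epsilon}$ for $\epsilon=1,2$. Suppose that $N\ge r^2(|S|+8d+8)$ and
\begin{equation}\label{eq:nonzero}
 H_d\big(\PConf_N(\Sigma),V_1(E_N^1)\otimes V_2(E_N^2)\otimes\K\big)\ne0.
\end{equation}
Then $|V_1|\le2d$.
\end{theorem}

We show that \eqref{eq:nonzero} persists as $N$ increases, and finish in \S\ref{sec:prooftop} by counting dimensions. We use the terms \emph{grading}, \emph{slim}, \emph{scale} and \emph{bounded} defined in Appendix~\ref{app:dg}. The grading is always the number of points.

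\subsection{Homology of configuration spaces}

Let $L_1,\dots,L_N$ be local systems of vector spaces on a punctured plane $Y$. The dual of the Leray spectral sequence of $\PConf_N(Y)\subset Y^N$, described by Totaro \cite{To}, converges to $H_*(\PConf_N(Y),\boxtimes L_i)$. It starts from
\begin{equation}\label{eq:totaro}
 \bigoplus_{\text{partitions of }\{1,\dots,N\}}\ \bigotimes_{\text{blocks }J}H_*\Big(Y,\bigotimes_{i\in J}L_i\Big)\otimes H_{|J|-1}(\PConf_J(\C)).
\end{equation}
It is natural for open embeddings, disjoint unions and forgetting points. In a term of total degree $d$, at least $N-2d$ blocks are singletons contributing $H_0$.

For a local system $F$ of super vector spaces, put $\mathcal C(Y)=\bigoplus_NC_*(\Conf_N(Y),F^{\boxtimes N})$. Taking $\mathfrak S_N$-coinvariants in \eqref{eq:totaro} gives a spectral sequence
\begin{equation}\label{eq:sym}
 \Sym H_0(Y,F)\otimes\Sym\mathsf W(Y)\Longrightarrow H_*\mathcal C(Y).
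\end{equation}
Here $\mathsf W(Y)$ collects the one-block terms of positive degree. It is slim.

\subsection{Exterior algebras}

Fix a large integer $b$, and spaces $\sB,\sB'$ of dimension $b$. For a free module $E$ of rank $R$ put
\[
 \sF(E)={\textstyle\bigwedge}(E^*\otimes\sB)\otimes{\textstyle\bigwedge}(E\otimes\sB')\cong{\textstyle\bigwedge}\big(E\otimes(\sB^*\oplus\sB')\big)\otimes(\det E)^{-b}.
\]
The first description gives a polynomial action of $\GL(\sB)$ which fixes $1$. The second gives a polynomial action of $\GL_{2b}$, for which $1$ is a highest weight vector. The functor $\sF$ takes sums to tensor products. Call the weight under scalars of $\GL(E)$ the \emph{charge}, and let $\sF_0$ be the part of charge zero. Skew Howe duality \cite{How} says that
\begin{equation}\label{eq:howe}
 \sF_0(E)=\bigoplus_{\alpha_1,\beta_1\le b}V_{\alpha,\beta}(E)\otimes\mathbb S_{(R-\beta'_b,\dots,R-\beta'_1,\alpha'_1,\dots,\alpha'_b)}(\C^{2b}).
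\end{equation}
The highest weight vector of the last factor has type $\mathbb S_{\beta'}(\sB)$ under $\GL(\sB)$.

We use two groups, each with a scale. For $\mathbb G=\GL_{2b}^2\times\GL_b$, let $\II_M$ consist of the polynomial representations whose highest weights $(\lambda^1,\lambda^2,\mu)$ all satisfy
\[
 \lambda^1_b,\lambda^2_b\ge r(M-1),\qquad\mu_1\ge M-1.
\]
For $\mathbb L=\GL(\sB)^2\times\mathbb G_m$, let $\JJ_M$ consist of those whose highest weights $(\gamma^1,\gamma^2,e)$ all satisfy
\[
 \max\{r\gamma^1_1,\ r\gamma_1^2,\ e\}\ge M.
\]
Both are scales by the Littlewood--Richardson rule. The factor $\mathbb G_m$ acts on $\C^b$ by $\mathrm{diag}(1,t,\dots,t)$.

\subsection{Adding points in an annulus}

Fix an identification of $\GG_\epsilon$, outside the unit disc, with $\OO^r$ tensored with a rank one system. Along a circle enclosing the unit disc and exactly $a$ points of $z$, the monodromy is $\eta_{\epsilon,a}=\eta_\epsilon\zeta_\epsilon^a$. For $z\in\Conf_N(\C^\times)$ consider the rank one system on $\C^\times\smallsetminus z$ with monodromy $\eta_{\epsilon,a}$ about $0$ and $\zeta_\epsilon$ about each point of $z$. Its $H^1_c$ is a free module $U^\epsilon_{a,N}$ of rank $N$.

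Since $\eta_{\epsilon,a}-1$ is a unit, a separating circle has no cohomology. Cutting along it gives
\begin{equation}\label{eq:cut}
 E^\epsilon_{a+N}=E^\epsilon_a\oplus(\OO^r\otimes U^\epsilon_{a,N}),\qquad U^\epsilon_{a,N+N'}=U^\epsilon_{a,N}\oplus U^\epsilon_{a+N,N'},
\end{equation}
canonically up to scalars on the summands. Rotating all the points outside the circle through a full turn induces the Dehn twist about it. This acts on the two summands by scalars whose ratio is the monodromy along the circle.

Define complexes with actions of $\mathbb G$ and $\mathbb L$ by
\begin{align*}
 \NN_N&=C_*\big(\Conf_N(\Sigma),\ \sF_0(E_N^1)\otimes\sF_0(E^2_N)\otimes(\C^b)^{\otimes N}\big),\\
 \RR_{a,N}&=C_*\big(\Conf_N(\C^\times),\ \sF_0(\OO^r\otimes U^1_{a,N})\otimes\sF_0(\OO^r\otimes U^2_{a,N})\otimes(\C^b)^{\otimes N}\big),
\end{align*}
where braids permute the factors $\C^b$. The spaces are aspherical, and we use the bar complexes of their fundamental groups. Scalars act trivially on $\sF_0$. So \eqref{eq:cut} and the shuffle product give associative equivariant products
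\[
 \NN_a\otimes\RR_{a,N}\to\NN_{a+N},\qquad\RR_{a,N}\otimes\RR_{a+N,N'}\to\RR_{a,N+N'}.
\]
We suppress $a$, as in Appendix~\ref{app:dg}, and call $\RR$ a graded dg algebra and $\NN$ a right module.

Let $\mathsf H_N$ be the coinvariants of the coefficients of $\RR_N$ under $\GL(U^1)\times\GL(U^2)\times\mathfrak S_N$. There is a map of algebras $\RR\to\mathsf H=\bigoplus\mathsf H_N$. By Howe duality and the Cauchy formula,
\begin{equation}\label{eq:H}
 \sF(\C^r\otimes\C^N)_{\GL_N}=\mathbb S_{(N^{br})}(\C^{2br})=\bigoplus_{\gamma_1\le N}\mathbb S_\gamma(\C^{r*}\otimes\sB)\otimes\mathbb S_\gamma(\C^r\otimes\sB').
\end{equation}
The product is equivariant and takes $1\otimes1$ to $1$, so it is the Cartan product. Thus $\mathsf H$ is the homogeneous coordinate ring of $\mathrm{Gr}(br,2br)^2\times\PP^{b-1}$.

We need two facts about such rings. The section ring of an ample line bundle on a flag variety is Koszul \cite[\S3.5]{BK}. If a Koszul algebra is a graded quotient of a standard graded polynomial ring, then its $i$th syzygies have grading at most $2i$, by a theorem of Backelin and Kempf; see \cite{ACI}. In our language, its $\Tor$ with the ground field over that polynomial ring is slim.

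\begin{lemma}\label{lem:H0}
Over $\K$ one has $H_0(\RR)=\mathsf H$.
\end{lemma}

\begin{proof}
It suffices to show that the braid group of $\C^\times$ is Zariski dense in $\PGL_N^2\times\mathfrak S_N$. Separate the points by concentric circles, so that each $U^\epsilon$ is a sum of $N$ lines. The Dehn twists about these circles are pure braids. As $\eta_{1,a},\eta_{2,a}$ are multiplicatively independent for every $a$, the closure contains the diagonal torus of $\PGL_N^2$.

The half twist $g$ of the $i$th and $(i+1)$st points acts through a $2\times2$ block. It has the Burau eigenvalue $-\zeta_\epsilon^{\pm1}$ on the class supported in a disc about the two points, and acts trivially on the quotient. So the block has non-zero trace, and hence a non-zero diagonal entry. Its off-diagonal entries are units, because at $\zeta_\epsilon=1$ it exchanges the stalks at the two points. Conjugating the $i$th diagonal matrix unit by $g$ and by $g^{-1}$ therefore produces both off-diagonal entries. Hence the Lie algebra of the closure contains the positive and negative simple root spaces of each factor. Finally, the braid group surjects onto $\mathfrak S_N$.
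\end{proof}

\begin{lemma}\label{lem:cells}
Over $\K$, the complex $\NN\Lo_\RR\K$ has homology only in degrees $d\ge N$ in grading $N$. In particular it is slim.
\end{lemma}

\begin{proof}
For $0\le j<N$ let $Y_j\subset\Conf_N(\Sigma)$ be the open set on which some circle $|x|=\varrho>1$ misses $z$ and encloses exactly $j$ of its points. The union $Y$ of the $Y_j$ is the set where $\max|z_i|>1$. For $j_1<\dots<j_u$,
\[
 Y_{j_1}\cap\dots\cap Y_{j_u}\simeq\Conf_{j_1}(\Sigma)\times\Conf_{j_2-j_1}(\C^\times)\times\dots\times\Conf_{N-j_u}(\C^\times).
\]
There the coefficient system $\mathsf M$ of $\NN_N$ splits according to the charges of the blocks. Suppose the total charges outside one of the circles are $(c_1,c_2)\ne0$. The Dehn twist about that circle is central, and acts by $(\eta_{1,a}^{c_1}\eta_{2,a}^{c_2})^{\pm1}\ne1$, so the summand is acyclic. What remains is $\NN_{j_1}\otimes\RR_{j_2-j_1}\otimes\dots\otimes\RR_{N-j_u}$, and the inclusions of intersections induce the products. By Mayer--Vietoris, the reduced bar complex for $\NN\Lo_\RR\K$ in grading $N$ computes $H_*(\Conf_N(\Sigma),Y;\mathsf M)$.

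Let $\iota\colon\Conf_N(\Sigma)\to\mathbb A^N$ be the inclusion into the space of monic polynomials. The dual of this relative homology is the cohomology of $R\iota_*\mathsf M^*$ with support in the compact set $\max|z_i|\le1$. Radial homeomorphisms show that it is unchanged when the radius increases. So it equals $H^*_c(\mathbb A^N,R\iota_*\mathsf M^*)$. As $\iota$ is an affine open immersion, $R\iota_*\mathsf M^*[N]$ is perverse. Artin's vanishing theorem finishes the proof.
\end{proof}

\subsection{Specializing to trivial monodromy}

\begin{prop}\label{prop:special}
Over $\K$, the complexes $\K\Lo_\RR\mathsf H$ and $\mathsf H\Lo_\RR\K$ are slim, and $\NN\Lo_\RR\mathsf H$ is $\II$-bounded.
\end{prop}

\begin{proof}
In each grading and each isotypic component, the bar complexes are complexes of flat $\OO$-modules in non-negative degrees with finitely generated homology. By semicontinuity it suffices to prove the assertions over the residue field. We work there, so $\zeta_1=\zeta_2=1$.

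\emph{Step 1: the coefficients.} Now $U^\epsilon$ is the sum of the stalks at the points of $z$, and there are exact sequences
\[
 0\to\bigoplus_i(\GG_\epsilon)_{z_i}\to E_N^\epsilon\to E_0^\epsilon\to0.
\]
Let $F=\sF(\GG_1)\otimes\sF(\GG_2)\otimes\C^b$, with parity given by the total charge. Then $\RR$ is the part of $\mathcal C(\C^\times)$ of charge $(0,0)$. The other parts are acyclic, since the full rotation acts on them by a scalar other than $1$. The exact sequences give $\NN$ a filtration by submodules whose associated graded is a summand of $\sF(E_0^1)\otimes\sF(E_0^2)\otimes\mathcal C(\Sigma)$. So we may replace $\NN$ by $\mathcal C(\Sigma)$.

Put $F_0=H_0(\C^\times,F)=\mathsf H_1$, and let $F'$ be the kernel of the surjection $F_0\to H_0(\Sigma,F)$. Put $\sP=\Sym F_0$ and $\sP'=\Sym(F_0/F')$.

\emph{Step 2: the annulus.} For $\C^\times$ the spectral sequence \eqref{eq:sym} is multiplicative. Its generators lie in the columns $0$ and $1$, so it degenerates. Thus $H_*\RR$ has a multiplicative filtration with associated graded $\sP\otimes\Sym\mathsf W(\C^\times)$. It follows that, for any graded $\sP$-module $M$, the homology of $M\Lo_\RR\mathsf H$ is a subquotient of
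\begin{equation}\label{eq:tor}
 \Tor^\sP(M,\mathsf H)\otimes\Sym\big(\mathsf W(\C^\times)[1]\big).
\end{equation}
The second factor is slim. For $M=\C$ so is the first, because $\mathsf H$ is Koszul. The same holds with the sides exchanged. This proves the first two assertions.

\emph{Step 3: the surface.} A linear form on $H_0(\Sigma,F)$ defines an operator on \eqref{eq:sym} for $\Sigma$: sum over the points, forgetting each in turn and applying the form to its label. On the initial page it is the corresponding derivative on $\sP'$. These operators and $\sP'$ generate a Weyl algebra, over which $\sP'$ is simple with only scalar endomorphisms. So each term of the limit page is $\sP'\otimes Y$, with $Y$ a subquotient of $\Sym\mathsf W(\Sigma)$ and hence slim. (This is the $\mathrm{FI}\sharp$ argument of \cite{CEF}.)

Filter the $H_*\RR$-module $H_*\mathcal C(\Sigma)$ first by degree and then by these terms. In view of \eqref{eq:tor}, it remains to show that the Koszul complex
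\[
 \mathcal K=\mathsf H\otimes{\textstyle\bigwedge}F'\simeq\sP'\Lo_\sP\mathsf H
\]
is $\II$-bounded.

\emph{Step 4: irreducibility.} Let $\mathsf H'=H_0(\mathcal K)=\mathsf H/F'\mathsf H$. Then $\mathsf H'_N$ is the space of coinvariants of
\[
 \sF(\C^r\otimes\C^N)^{\otimes2}\otimes(\C^b)^{\otimes N}
\]
under the group generated by $\GL_N^2\times\mathfrak S_N$ and $\pi_1(\Sigma)^N$. Let $N\ge2$, and take an off-diagonal matrix unit $1\otimes e_{ij}$ in the Lie algebra of either $\GL_N$. By Burnside's theorem, its conjugates under the $i$th copy of $\pi_1(\Sigma)$ span $\End(\C^r)\otimes e_{ij}$. Hence the group is Zariski dense in $\GL_{rN}^2\times\mathfrak S_N$.

So $\mathsf H'$ surjects, with kernel concentrated in grading $1$, onto the section ring of $\OO(r,r,1)$ on $\mathrm{Gr}(b,2b)^2\times\PP^{b-1}$. In grading $N$ this ring has highest weight $((rN)^b,(rN)^b,(N))$. Therefore $\mathsf H'$ is $\II$-bounded. The section ring is Koszul, and $\Tor_i^{\sP'}(\C,-)$ of the kernel has grading $i+1$, which is at most $2i$ for $i\ge1$. Therefore $\C\Lo_{\sP'}\mathsf H'$ is slim.

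An equivariant splitting of $F_0\to F_0/F'$ makes $\mathcal K$ a $\sP'$-algebra. The complex $Y=\C\Lo_{\sP'}\mathcal K\simeq\C\Lo_\sP\mathsf H$ is slim, with $Y_0=\C$. Put $Y'=\C\Lo_{\mathcal K}\mathsf H'$, and consider the triangle
\[
 Y_{\ge1}\Lo_{\mathcal K}\mathsf H'\to\C\Lo_{\sP'}\mathsf H'\to Y'.
\]
In grading $N$ the first term is filtered by the $Y_j\otimes Y'_{N-j}$ with $j\ge1$. By induction on $N$, the complex $Y'$ is slim. Lemma~\ref{lem:compare}, applied to $\mathcal K$ as a module over itself, now shows that $\mathcal K$ is $\II$-bounded.
\end{proof}

\subsection{Persistence of homology}

\begin{prop}\label{prop:persist}
Under the hypotheses of Theorem~\ref{thm:top}, \eqref{eq:nonzero} holds with the same partitions for every $N'\ge N$.
\end{prop}

\begin{proof}
Work over $\K$, and take $b\ge N,|V_1|,|V_2|$. By \eqref{eq:howe} and Schur--Weyl duality, $H_d(\NN_N)$ contains a highest weight vector $\xi\ne0$ for $\mathbb G$ belonging to $V_1$, $V_2$ and some partition $\mu$ of $N$. By Lemma~\ref{lem:H0}, Proposition~\ref{prop:special} and Lemma~\ref{lem:compare}, the module $\NN$ is $\II$-bounded. Reading off the weights from \eqref{eq:howe} gives
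\begin{equation}\label{eq:rows}
 (\beta^\epsilon)'_1\le r(|S|+4d+1),\qquad N-\mu_1\le4d+1.
\end{equation}

Let $\sigma\in\RR_1$ be the $0$-cycle with coefficient $1\otimes1\otimes e_1$. It is a highest weight vector for $\mathbb G$ and is fixed by $\mathbb L$. Write $\RR/\sigma$ and $\NN/\sigma$ for the cones of right multiplication by $\sigma$. The first is a left $\RR$-module, and
\[
 \NN/\sigma\simeq\NN\Lo_\RR\RR/\sigma,\qquad\mathsf H/\sigma\mathsf H\simeq\mathsf H\Lo_\RR\RR/\sigma,
\]
the latter because $\mathsf H$ is a domain.

We claim that $\mathsf H/\sigma\mathsf H$ is $\JJ$-bounded. The map $\sigma\colon\mathsf H_{N-1}\to\mathsf H_N$ is a tensor product of three injections, so it suffices to check their cokernels. The cokernel on $\Sym^N\C^b$ has $\mathbb G_m$-weight $N$. Each of the other two is the part of \eqref{eq:H} with $\gamma_1=N$. For such $\gamma$, the representation $\mathbb S_\gamma(\sB^{\oplus r})$ is contained in $\Sym^N(\sB^{\oplus r})$ tensored with a polynomial representation. Every summand $\bigotimes_i\Sym^{n_i}\sB$ of $\Sym^N(\sB^{\oplus r})$ has some $n_i\ge N/r$. This proves the claim.

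By Proposition~\ref{prop:special} and Lemma~\ref{lem:compare}, $\RR/\sigma$ is $\JJ$-bounded. By Lemma~\ref{lem:cells} and \eqref{eq:cells}, so is $\NN/\sigma$. Hence the kernel of $\sigma\colon H_d(\NN_{N'})\to H_d(\NN_{N'+1})$ lies in $\JJ_{N'-4d-3}$.

The vectors $\xi\sigma^j$ all have $\mathbb L$-type $((\beta^1)',(\beta^2)',N-\mu_1)$. By \eqref{eq:rows} and the inequality $r^2(|S|+4d+1)<N-4d-3$, this type occurs in none of those kernels. So $\xi\sigma^j\ne0$ for all $j$. It is a highest weight vector, and by \eqref{eq:howe} it belongs to the same $\alpha^\epsilon,\beta^\epsilon$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:top}}\label{sec:prooftop}

Work over $\K$ and put $j=|V_1|$. Let $a\to\infty$, with all implied constants independent of $a$. Put $n=a+|V_2|$, take $N=10n$, and let
\[
 \mathsf T=\End(E_N^1)^{\otimes a}\otimes\End(E_N^2)^{\otimes|V_2|}.
\]
Since $E_N^1$ has rank at least $2a$, the multiplicity of $V_1$ in the first factor is at least $\binom aj^2(a-j)!$, the number of ways to contract $a-j$ pairs of indices; see \cite{Ko}. So Proposition~\ref{prop:persist} gives
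\begin{equation}\label{eq:lower}
 \dim H_d(\PConf_N(\Sigma),\mathsf T)\gg a!\,a^j.
\end{equation}

We now bound this dimension from above. The monodromies at $z$ and $\infty$ are non-trivial scalars. Hence the dual of $E_N^\epsilon$ is $H^1_c(\C\smallsetminus z,\GG_\epsilon^\vee\otimes(\LL_z^\epsilon)^{-1})$, where $\GG_\epsilon^\vee[2]$ is the Verdier dual of $\GG_\epsilon$. The complex $\GG^\vee_\epsilon$ lies in degrees $0$ and $1$, and degree $1$ occurs only where $\GG_\epsilon$ has zero stalk. By the K\"unneth formula, the group in \eqref{eq:lower} is $H_c^{2N+2n-d}$ of
\[
 \{(z,x)\in\PConf_N(\Sigma)\times\C^{2n}:x_i\ne z_{i'}\text{ for all }i,i'\},
\]
with coefficients in the product of these sheaves. There is one variable $x_i$ for each factor $E_N^\epsilon$ or $E_N^{\epsilon*}$.

Call $x$ \emph{neutral} if, for each $\epsilon$, the variables of $E^\epsilon_N$ and those of its dual form the same multiset. This is a closed condition. If $x$ is not neutral, each point of $z$ carries a rank one system on $\Sigma\smallsetminus x$ which is non-trivial, by the independence of $\zeta_1,\zeta_2$. By \eqref{eq:totaro}, the fibre over $x$ has no compactly supported cohomology above degree $3N/2+n$. So the non-neutral part has none above degree $3N/2+5n=2N$, and may be ignored for large $a$.

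Stratify the neutral part by recording which $x_i$ coincide and which equal each point of $S$. A stratum on which $x$ takes $n-e$ values in $\Sigma$ arises from a pairing of the variables by $e$ mergers. So there are $O(a!\,a^{2e})$ such strata. Each is a copy of $\PConf_{N+n-e}(\Sigma)$ and contributes its homology in degree $d-2e$, so only $e\le d/2$ matters. The coefficients form an external product of local systems of bounded rank, in degree zero, times a constant space of bounded dimension. All but at most $e$ of the factors are trivial or equal to $\End\GG_\epsilon$, and these have one-dimensional $H_0$. By \eqref{eq:totaro} the homology has dimension $O(a^{2(d-2e)})$.

The total is $O(a!\,a^{2d})$. Comparison with \eqref{eq:lower} gives $j\le2d$.\qed

\section{Application to Explicit Abelian Varieties}\label{sec:ab}

\begin{cor}
Let $\rho$ be the first $\ell$-adic cohomology of one of the following abelian varieties of dimension $g$ over $\F_q(t)$:
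\begin{enumerate}
\item an elliptic curve with non-constant $j$-invariant, in characteristic at least $5$;
\item the Jacobian of $y^2=f(x)(x-t)$, with $q$ odd and $f\in\F_q[x]$ monic and square free of degree $2g$.
\end{enumerate}
Fix $\kappa$ and $q\ge q_0(2g,\kappa)$. Then, for a proportion of the square-free $c\in\MM_m$ which tends to $1$ as $m\to\infty$,
\[
 \frac{\phi(c)}{q^{2n}}\Var_A[S_{n,c}(A)]=\min\{n,2gm\}+O((\log m)^B)\qquad(1\le n\le\kappa m).
\]
For a proportion of the primes $c\in\MM_m$ which tends to $1$, the error is $O(1)$.
\end{cor}

\begin{proof}
In both cases $\rho$ is pure of weight one. In the first it is tame because the characteristic is at least $5$, and geometrically irreducible by \cite[3.5.5]{De}. The second is the family studied in \cite{HKR}, for which tameness and irreducibility are in \cite[\S10.1]{KS}. Apply Theorem~\ref{thm:main}.
\end{proof}

\appendix

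\section{Comparing a Module with its Reduction}\label{app:dg}

Work over a field $K$ of characteristic zero, with polynomial representations of a product of general linear groups. Complexes have a homological \emph{degree} $d\ge0$ and an extra \emph{grading} $N\ge0$. A complex $Y$ is \emph{slim} if $H_d(Y_N)=0$ whenever $N>2d$.

A \emph{scale} $\II$ is a decreasing sequence $(\II_M)_{M\in\mathbb Z}$ of classes of representations. Each class is closed under sums, subquotients and tensor product with any polynomial representation, and contains everything if $M\le0$. A complex $Y$ is \emph{$\II$-bounded} if $H_d(Y_N)\in\II_{N-4d}$ for all $d$ and $N$. The tensor product of a slim complex and an $\II$-bounded one is $\II$-bounded.

Let $\RR$ be a graded dg algebra with $\RR_0=K$. Let $M$ be a right module and $M'$ a left module. Minimal semi-free resolutions show that $H_*(M\Lo_\RR M')$ is a subquotient of each of
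\begin{equation}\label{eq:cells}
 H_*(M\Lo_\RR K)\otimes H_*(M')\qquad\text{and}\qquad H_*(M)\otimes H_*(K\Lo_\RR M').
\end{equation}
We also allow $\RR_N=\RR_{a,N}$ to depend on a starting index $a$. Then $\RR$ is a dg category, with $\RR_{a,N}$ the morphisms from $a$ to $a+N$. Tensor products match consecutive indices, all conditions are imposed for every $a$, and the arguments are unchanged.

\begin{lemma}\label{lem:compare}
Let $\mathsf H=H_0(\RR)$, and suppose that $K\Lo_\RR\mathsf H$ is slim. If $M\Lo_\RR\mathsf H$ is $\II$-bounded, then so is $M$. The same holds with left and right exchanged.
\end{lemma}

\begin{proof}
Let $I$ be the fibre of $\RR\to\mathsf H$. Its homology lies in positive degrees, and hence so does that of $K\Lo_\RR I$. For $d'\ge1$ we have $H_{d'}(K\Lo_\RR I)=H_{d'+1}(K\Lo_\RR\mathsf H)$. This is supported in gradings $N'\le2(d'+1)\le4d'$. Now use induction on $d$ and the exact sequence
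\[
 H_d(M\Lo_\RR I)\to H_d(M)\to H_d(M\Lo_\RR\mathsf H).
\]
By \eqref{eq:cells}, the first term in grading $N$ is built from the $H_{d-d'}(M_{N-N'})$ tensored with polynomial representations. These lie in $\II_{N-N'-4(d-d')}\subset\II_{N-4d}$.
\end{proof}

\section{Bounding Betti Numbers}

We adapt the method of Wan and Zhang \cite{WZ}, which combines weak Lefschetz with specialization.

\begin{prop}\label{prop:betti}
Let $\mathcal F_1,\dots,\mathcal F_h$ be sheaves on $\mathbb A^1/\F_q$ of generic rank at most $r$. Suppose they are everywhere tame, have no punctual sections, and are lisse outside a set of at most $M$ geometric points. Let $a_i$ be the coefficient function of the Euler product of $\mathcal F_i$, or of its reciprocal. Let $n=\sum n_i\le M$, and let $P$ be a polynomial of degree at most $3$ on $Y=\prod\MM_{n_i}$. Then
\[
 \sum_{f\in Y(\F_{q^e}),\ P(f)\ne0}\ \prod_ia_i(f_i)=\sum_{i\le C^M}\pm\gamma_i^e\qquad(e\ge1),
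\]
where the signs and the $\gamma_i$ do not depend on $e$, and $C$ depends only on $r$ and $h$.
\end{prop}

\begin{proof}
Let $G=\prod\mathfrak S_{n_i}$. Up to sign, the summand is the trace function of a perverse sheaf $\mathcal K$. This is the isotypic part, for a product of trivial and sign characters of $G$, of the direct image of $\boxtimes_i\mathcal F_i^{\boxtimes n_i}[n]$ under $\mathbb A^n\to Y$. We must bound $H^j_c(U,\mathcal K)$ for $U=\{P\ne0\}$ and $0\le j\le n$.

Deligne's weak Lefschetz theorem \cite[Cor.~3.4.1]{Ka} says the following for a perverse sheaf $\mathcal K$ on a quasi-projective variety $U$ and a general hyperplane section $U'$. The complex $\mathcal K[-1]|_{U'}$ is perverse, and the Gysin map $H_c^{i-2}(U',\mathcal K)\to H^i_c(U,\mathcal K)$ is surjective for $i=1$ and bijective for $i>1$. So $\dim H^j_c(U,\mathcal K)\le\dim H_c^{-j}(U_j,\mathcal K)$, where $U_j$ is the section by $j$ general affine hyperplanes.

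Lift the sheaves to the Witt ring of $\bar\F_q$. Lift $P$ and the hyperplanes to polynomials of multidegrees $(3,\dots,3)$ and $(1,\dots,1)$ which are general in characteristic zero. On the resulting affine scheme, $\mathcal K[1-j]$ lies in non-negative perverse degrees. By Artin vanishing over a trait, due to Gabber \cite[\S2]{Il}, so does its direct image with compact supports. Hence $H_c^{-j}$ of the special fibre injects into that of the generic fibre $U_j^\circ$. By weak Lefschetz for the Segre embedding, the latter has dimension at most $|\chi_c(U_j^\circ,\mathcal K)|+|\chi_c(U_{j+1}^\circ,\mathcal K)|$.

It remains to bound these Euler characteristics over $\C$. By an equivariant triangulation, each is an average over $g\in G$ of signed Euler characteristics of the fixed loci of $g$ in the preimage of $U_j^\circ$. These are weighted by the product, over the cycles of $g$, of the stalk dimensions. Let $g$ have cycle lengths $\lambda_1,\dots,\lambda_l$. Write each stalk dimension as a constant on $\PP^1$ minus multiples of at most $M+1$ points. In a term where $u$ cycles are left free, Bertini's theorem gives the Euler characteristic
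\[
 \int_{(\PP^1)^u}\prod_i(1+2h_i)\,\frac{H^j}{(1+H)^j(1+3H)},\qquad H=\sum_i\lambda_ih_i,
\]
where $h_i$ is the point class of the $i$th free factor. This is at most $C^Mu!\prod\lambda_i$ in absolute value. Since $(M+1)^{l-u}u!\le e^{M+1}l!$, the contribution of $g$ is at most $C^Ml!\prod\lambda_i$.

In a single symmetric group $\mathfrak S_v$, the average of $l!\prod\lambda_i$ is the number of compositions of $v$, which is at most $2^v$. So its average over $G$ is at most $(2h)^n$. The total Betti number is therefore at most $C^M$, and the trace formula gives the result.
\end{proof}

\end{document}
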